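# An inequality for relative entropy at phase coexistence, and the Lifshitz–Slyozov law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be the Gibbs measure of the Widom–Rowlinson fluid in a cube of side $2L$ in $\mathbb R^d$, $d\ge2$, at a low temperature point of the liquid–vapour coexistence line. We prove that every probability measure $p$ satisfies
$$D(p\Vert q)\le \mathrm{Const.}\;L^2(\log L)^a\sum_k D\big(p^{(k)}(\cdot|\bar Y^{(k)})\,\Vert\,Q^{(k)}(\cdot|\bar Y^{(k)})\big),$$
where $p^{(k)}$ and $Q^{(k)}$ are the local specifications in unit cubes. The exponent $2$ is optimal. We also consider the dynamics that conserves particles inside the cube and exchanges them with a reservoir at the boundary. Its mixing time lies between constant multiples of $L^3$ and $L^3(\log L)^a$, which is the time scale predicted by Lifshitz and Slyozov. The proofs use a virial identity, localized near the phase boundaries, in place of weak dependence.

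*Key words and phrases:* relative entropy, Gibbs sampler, phase coexistence, Widom–Rowlinson model, Kawasaki dynamics, stress tensor.

## 1. Introduction.

This paper asks how well the local specifications of a measure control relative entropy at a first order phase transition.

**Definition.** The relative entropy of $p$ with respect to $q$ is $D(p\Vert q)=\int\log(dp/dq)\,dp$ if $p\ll q$, and $\infty$ otherwise.

**Definition.** Let $p$ and $q$ live on a product space, and let $Y$ have law $p$. Write $\bar Y^{(k)}$ for $Y$ without its $k$-th component. The *local specifications* $p^{(k)}$ and $Q^{(k)}$ are the conditional laws of the $k$-th component under $p$ and $q$, given the others. We put
$$D_k(p)=\mathbb E\,D\big(p^{(k)}(\cdot|\bar Y^{(k)})\,\Vert\,Q^{(k)}(\cdot|\bar Y^{(k)})\big).$$

Marton [1] proved that weakly dependent measures on Euclidean spaces satisfy
$$D(p\Vert q)\le K\sum_kD_k(p)\qquad\text{for all }p,\tag{1.1}$$
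with $K$ independent of the dimension. She derived from it a logarithmic Sobolev inequality and entropy contraction for the Gibbs sampler. Inequality (1.1) has since been proved under other conditions of weak dependence [2], under strong spatial mixing [3], and under strong log-concavity [4]. These conditions exclude phase coexistence.

When two phases coexist, $K$ must grow with the size $L$ of the system. A droplet of the phase not selected by the boundary has large relative entropy, although its local specifications are nearly correct. Physics predicts how long such a droplet lives:

- time $L^2$, if particles can be created and removed everywhere (Lifshitz [5]);
- time $L^3$, if they have to be carried away (Lifshitz and Slyozov [6]).

The difficult direction is to show that the system is never slower than this. We establish both exponents, the first in the form (1.1), for the liquid–vapour model of Widom and Rowlinson [7] in every dimension $d\ge2$. Earlier work is discussed at the end of Section 2.

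## 2. Statement of the results

**Notation:**

- $B(x,r)$ is the open ball, and $|\cdot|$ is volume.
- $\omega$ is a finite subset of $\mathbb R^d$, and $U(\omega)=\bigcup_{x\in\omega}B(x,1)$.
- $v(x,\omega)=|B(x,1)\setminus U(\omega)|$, and $b(x,\omega)=z\,e^{-zv(x,\omega)}$.
- $\Lambda=[-L,L]^d$, where $L\ge3$ is an integer.
- $\Delta_k$ are the unit cubes with integer vertices. The union of $\Delta_k$ and the unit cubes touching it is $\Delta_k^+$.

**Definition.** For a bounded Borel set $V$, the Widom–Rowlinson measure $q_V$ has density proportional to $\exp(-z|U(\omega)|)$ with respect to the Poisson process of intensity $z$ in $V$. We write $q=q_\Lambda$. Its $k$-th component is $\omega\cap\Delta_k$.

Here the activity and the inverse temperature both equal $z$. For large $z$ this is the coexistence line: in infinite volume there are a vapour phase and a liquid phase [8], [9]. The empty boundary condition selects the vapour.

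In the following theorems $d\ge2$ and $z\ge z_0(d)$. The exponent $a$ depends only on $d$, and $C_z$ only on $d$ and $z$.

**Theorem 1.** *For every $L$ and every probability measure $p$ on the configurations in $\Lambda$,*
$$D(p\Vert q)\le C_z\,L^2(\log L)^a\sum_kD_k(p).\tag{2.1}$$

**Theorem 2.** *If (1.1) holds for $q$, then $K\ge L^2/\big(C_z(\log L)^a\big)$.*

Let $\Gamma$ be the Gibbs sampler that resamples one of the $(2L)^d$ unit cubes, chosen uniformly. Convexity of relative entropy gives, as in [1]:

**Corollary to Theorem 1.** *For all $p$ and $m$,*
$$D(p\Gamma^m\Vert q)\le\Big(1-\frac1{C_zL^{d+2}(\log L)^a}\Big)^mD(p\Vert q).$$

**Definition of the conservative dynamics.** A particle $x\in\omega$ jumps to $x'\in\Lambda$, $|x'-x|_\infty\le2$, at rate $b(x',\omega\setminus x)\,dx'$. In the boundary layer $\Lambda\setminus[-L+1,L-1]^d$, and only there, particles are born at rate $b(x,\omega)\,dx$ and die at rate $1$.

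This Kawasaki dynamics is reversible for $q$. Let $t_{\rm mix}$ be the first time at which its law is within total variation $1/4$ of $q$, for every initial configuration of at most $L^{d+1}$ particles. Some restriction on the initial number is necessary, since the model has no hard core.

**Theorem 3.** *For all large $L$,*
$$L^3/C_z\le t_{\rm mix}\le C_z\,L^3(\log L)^a.$$

The closest earlier results concern the low temperature Ising model with plus boundary condition. Bodineau and Martinelli [10] proved that its logarithmic Sobolev constant is at least $L^2$, up to logarithms, in every dimension. Theorem 2 is the analogue of their bound. For $d=2$, the mixing time of Glauber dynamics was shown to be quasi-polynomial in [11], and recently polynomial by Ganguly and Gheissari [12]. The exponent $2$ is known at zero temperature [13], [14].

For Kawasaki dynamics, diffusive relaxation is known under mixing conditions [15]. In the planar Ising model with free boundary, relaxation at low temperature is exponentially slow [16]. Kohn and Otto [17] proved one side of the Lifshitz–Slyozov law for the Cahn–Hilliard equation, and our lower bound in Theorem 3 follows their comparison of dissipation with transport. We know of no published upper bound with either sharp exponent for a short range particle system at a fixed positive temperature in the coexistence region.

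**Remark.** The proof uses the continuous translation invariance of the interaction, and does not apply to lattice models. It requires large $z$, and it does not remove the logarithms.

## 3. Proof of Theorem 1.

Dilating a droplet increases its surface energy. We use this to bound the amount of phase boundary under $p$ by about $L^2\sum_kD_k(p)$ (Propositions 1–3). The main difficulty is thermal noise, which occupies a volume rather than a surface and has to be cancelled accurately. We then bound $D(p\Vert q)$ by the amount of phase boundary and the local entropies (Proposition 4).

The constants $c,C$ depend only on $d$. The letter $\varepsilon$ denotes quantities that tend to $0$ as $z\to\infty$, uniformly in everything else.

Let $\psi(s,t)=s\log(s/t)-s+t$. This function is jointly convex, and
$$\operatorname{Ent}(f|\mathcal F):=\mathbb E\psi(f,\mathbb E[f|\mathcal F])$$
is the minimum of $\mathbb E\psi(f,f')$ over $\mathcal F$-measurable $f'$. For trivial $\mathcal F$ we write $\operatorname{Ent}f$. Under $q_V$, let $E_k$ be the conditional expectation given $\omega\setminus\Delta_k$, and put
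$$\Phi(f)=\sum_k\mathbb E\psi(f,E_kf),\qquad\gamma_k=(g-E_kg)^2,\qquad\gamma(B)=\sum_{\Delta_k\subset B}\gamma_k,\qquad\mathcal E(g)=\sum_k\mathbb E\gamma_k.$$
Then $\mathcal E(\sqrt f)\le\Phi(f)$. If $p=fq$, then $\Phi(f)=\sum_kD_k(p)$, and we also write $\Phi(p)$.

In a region covered by $j$ unit cubes, with any boundary condition, the fluid has density between $e^{-C_zj}$ and $e^{C_zj}$ with respect to the Poisson process. Product measures satisfy (1.1) with $K=1$, and likewise for variance. Hence in such a region
$$\operatorname{Ent}f\le e^{C_zj}\Phi(f),\qquad\operatorname{Var}g\le e^{C_zj}\mathcal E(g),\qquad\operatorname{Ent}f\le\Phi(f)+C_zj\,\mathbb Ef.\tag{3.1}$$
The first two bounds are the perturbation argument of Holley and Stroock [18]. In particular, we may assume that $L$ is large.

Let $P(L)\ge1$ be the least constant such that $\operatorname{Var}g\le P(L)\mathcal E(g)$ under $q_V$, for all $V\subset[-L,L]^d$.

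**Auxiliary Theorem.** $P(L)\le C_zL^2(\log L)^C$.

**Tightening Lemma.** *Suppose that $\operatorname{Ent}f\le K_1\Phi(f)+K_2\mathbb Ef$ and $\operatorname{Var}\sqrt f\le K_3\Phi(f)$ for all $f\ge0$, where $K_2\ge1$. Then $\operatorname{Ent}f\le C(K_1+K_2K_3)\Phi(f)$.*

Both are proved in Section 4. The Auxiliary Theorem is used only in the last paragraph of the present section.

### The two-colour representation

Call the points of $\omega$ *red*. Given $\omega\sim q_V$, let $\eta$ be a Poisson process of *blue* points of intensity $z$ on $\mathbb R^d\setminus U(\omega)$. Denote the law of $\sigma=(\omega,\eta)$ by $\nu_V$. It is the law of two independent Poisson processes, the red one confined to $V$, conditioned on points of different colours being at distance at least $1$. Mecke's formula gives
$$\mathbb E\sum_{x\in\omega}F(x,\omega\setminus x,\eta)=z\int_V\mathbb E\big[1_{\{x\notin U(\eta)\}}F(x,\omega,\eta)\big]dx,\tag{3.2}$$
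and similarly for blue points. Given $\omega$, the mean of $z1_{\{x\notin U(\eta)\}}$ is $b(x,\omega)$.

Points of one colour are *linked* if their distance is less than $2$. A *cluster* is a connected component for this relation. The density of $q_V$ factorizes over clusters. So, given the clusters meeting a fixed set, the remaining points have law $q_{V'}$ for some $V'\subset V$.

Divide the unit cubes into *cells* of side $1/(10d)$. Cells are adjacent if they touch. A cell is *pure* if all cells within distance $1/2$ of it contain points of $\sigma$. These points then have one colour, and points of the other colour are at distance more than $1.3$ from the cell. A *contour* is a connected set of impure cells.

We use the fact that the outer boundary of a finite connected set of cells is connected [19].

**Lemma 1.** *Let $W$ be a finite connected set of cells that meets no contour of diameter $\ge s$. Then there is a colour, called the sea colour, with two properties. One cluster of this colour comes within distance $s+1$ of every point of $W$. Every cluster of the other colour that meets $W$ has diameter $<s$.*

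*Proof.* Fill in the maximal contours meeting $W$, and let $F_i$ be the maximal sets so obtained. The set $W\setminus\bigcup F_i$, together with the outer boundaries of the $F_i$, is connected and pure. Its points therefore belong to one cluster. A point of the other colour in $W$ lies in some $F_i$. Its cluster cannot leave $F_i$, because a link cannot cross a pure cell of the opposite colour. ∎

The next lemma uses the random cluster representation [9] and the exchange of clusters between two copies [20], [21].

**Lemma 2.** *Let $\sigma\sim\nu_V$ and $\sigma'\sim\nu_{V'}$ be independent, and let $t\ge0$, $r\ge10$.*

*(a) With probability at least $1-e^{-cz(1+t)}$, a given unit cube meets neither a contour of $\sigma$ of diameter $\ge t$, nor a cluster of $\omega\cup\omega'$ of diameter $\ge t$.*

*(b) Suppose that $V$ and $V'$ agree in $B(y,5r)$. Let "in" and "out" denote restriction to $B(y,2r)$ and to the complement of $B(y,5r)$. Then the laws of $(\sigma_{\rm in},\sigma_{\rm out})$ and $(\sigma'_{\rm in},\sigma_{\rm out})$ are within total variation $e^{-czr}$.*

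*(c) Let $V_1,V_2\subset V$ be at distance at least $r$, with $\operatorname{diam}V_1\le10r$. Let $O_i$ be the event $\omega\cap V_i=\emptyset$. Then $q_V(O_1\cap O_2)\le(1+e^{-czr})q_V(O_1)q_V(O_2)$.*

*Proof.* Forget the colours. The resulting process has density proportional to $2^\kappa$ with respect to the Poisson process, where $\kappa$ counts the components contained in $V$ when points at distance less than $1$ are joined. Adding a point lowers $\kappa$ by at most $C$. Hence
$$\nu_V(j\text{ given cells are empty})\le e^{-czj}.\tag{3.3}$$

Consider the cells met by a cluster of $\omega\cup\omega'$ and its links. A cell of their outer boundary is within distance $1.1$ of a red point of one copy, so it is not pure blue in that copy. It is not pure red either, since it would then contain a point of the cluster. Thus each event excluded in (a) produces a connected set of $j\ge\max(1,t)$ cells that meets or surrounds a cell of the cube, each cell being impure in some copy. Then one copy has $cj$ empty cells, which can be chosen in at most $C^j$ ways. Now (3.3) gives (a).

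For (b), take the clusters of $\omega\cup\omega'$ meeting $B(y,2r+1)$. If all have diameter $<r$, exchange their red points between the copies. Exchange also the blue points lying in $B(y,2r)$ or within distance $1$ of these clusters. This involution preserves the measure, swaps the inner parts and fixes the outer parts. Apply (a).

For (c), take $V'=V$. Suppose that $\omega\in O_1\cap O_2$ and no cluster of $\omega\cup\omega'$ meets both $V_i$. Exchanging the clusters that meet $V_1$ maps the pair into $O_2\times O_1$. Apply (a), noting that $q_V(\cdot|O_1\cap O_2)=q_{V\setminus(V_1\cup V_2)}$. ∎

**Notation.** For bounded $h,h'$ we write
$$h\preceq h'+K\mathcal E$$
if $\mathbb Eg^2h\le\mathbb Eg^2h'+K\mathcal E(g)$ for all bounded $g=g(\omega)$. Unless stated otherwise, the underlying measure is $\nu_\Lambda$.

**Lemma 3.** *Let $q'$ be the law of the fluid in $V'\supset V$, with any boundary condition. If $h(\omega)$ is increasing, an inequality $h\preceq\delta+K\mathcal E$ with constant $\delta$ passes from $q'$ to $q_V$. If $h$ is decreasing, it passes from $q_V$ to $q'$.*

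*Proof.* Let $\omega_t$ be the stationary process that resamples each unit cube at rate $1$. By the Feynman–Kac formula, the inequality is equivalent to
$$\mathbb E\exp\Big(\frac1K\int_0^th(\omega_u)\,du\Big)\le e^{\delta t/K}\qquad\text{for all }t.$$
Indeed, the Feynman–Kac semigroup preserves positivity, so its growth rate is attained on the constant function. Since $b(x,\omega)$ increases with $\omega$, the local specifications are stochastically monotone [22]. The two processes can therefore be coupled so that the one for $q_V$ is contained in the other. ∎

### The stress tensor

Write $U=U(\omega)$, and let $n$ denote outer normals. For a matrix field $A$ define
$$T(A)=\int\operatorname{tr}A\,\big(1_U-1_\Lambda e^{-zv}\big)dx-\int_{\partial U}\int_0^1n\cdot A(y-sn)\,n\;ds\,dy.$$
This is the Irving–Kirkwood stress [23] of the model, up to normalization. Put $T^\circ(A)=T(A)-\mathbb ET(A)$. When $A$ is random, it is held fixed in this expectation.

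Each $y\in\partial U$ is joined to the particle $y-n$ by a unit segment. These open segments are disjoint, since each lies in the Voronoi region of its particle. They fill a union $\mathcal C$ of cones, and an area element $dy$ contributes volume $dy/d$. Thus $\partial U$ has bounded area in each unit cube. Consequently $|T(A)|\le Cr^d\Vert A\Vert_\infty$ if $A$ is supported in a ball of radius $r\ge1$.

For a vector field $\Psi$ put
$$\operatorname{Vir}(\Psi)=\sum_{x\in\omega}\Psi(x)\cdot\nabla v(x,\omega\setminus x)-\int_\Lambda\Psi\cdot\nabla v\;b\,dx.$$
For nonrandom $\Psi$, (3.2) shows that this has mean zero, even conditionally on the configuration outside the support of $\Psi$.

The vector $\nabla v(x,\omega\setminus x)$ is the integral of $n$ over $\partial U\cap\partial B(x,1)$. The divergence theorem in $U$ and in $\Lambda$ therefore gives, for smooth $\Psi$,
$$\operatorname{Vir}(\Psi)=T(\nabla\Psi)+\int_{\partial\Lambda}\Psi\cdot n\,e^{-zv}.$$
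Subtracting the mean, we obtain the *virial identity*
$$\operatorname{Vir}(\Psi)=T^\circ(\nabla\Psi)+\int_{\partial\Lambda}\Psi\cdot n\,\big(e^{-zv}-\mathbb Ee^{-zv}\big).\tag{3.4}$$

The next lemma expresses the equality of the pressures of liquid and vapour.

**Lemma 4.** *If the $3$-neighbourhood of the support of $A$ lies in $\Lambda$, then $\mathbb ET(A)$ does not change when $T$ is computed from $\eta$ instead of $\omega$.*

*Proof.* By (3.2), $\mathbb ET(A)$ equals
$$\int\operatorname{tr}A\,\big[1-\mathbb P(x\notin U(\omega))-\mathbb P(x\notin U(\eta))\big]dx$$
minus
$$z\int\!\!\int_{S^{d-1}}\!\int_0^1n\cdot A(x+sn)n\;\mathbb P\big(x\notin U(\eta),\ x+n\notin U(\omega)\big)\,ds\,dn\,dx.$$
The substitution $(x,n,s)\mapsto(x+n,-n,1-s)$ shows that this is symmetric in the colours. ∎

Let $\rho(x)$ be the distance from $x$ to the complement of $\overline U$, and let $Z=\{x\in U:\rho(x)<1\}$. Then $v>0$ exactly where $\rho<1$. Almost surely $\mathcal C\subset Z$.

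**Lemma 5.** *There are $R,c_0>0$, depending only on $d$, with the following property. Call an impure cell irregular if its $R$-neighbourhood contains less than volume $c_0$ of $Z\setminus\mathcal C$. For a unit cube $\Delta$ put*
$$H(\Delta)=\#\{\text{irregular cells in }\Delta\}+\int_{\Delta\cap\Lambda}e^{-zv}1_{\{v>0\}}dx.$$
*Given any $\sigma$ outside the $R$-neighbourhood of $\Delta$, the mean of $H(\Delta)$ is at most $\varepsilon$.*

*Proof.* Suppose that $\rho(x)=2$, and take $y$ with $|y-x|=2$ and $\rho(y)=0$. On each parallel translate of $[x,y]$ by at most $1/4$, the $1$-Lipschitz function $\rho$ crosses $(1-\delta,1)$. So $\{1-\delta<\rho<1\}$ has volume at least $c\delta$ in $B(x,3)$. Its part in $\mathcal C$ consists of tips of cones, of total volume at most $C\delta^d$. For a small fixed $\delta$ we get $|B(x,3)\cap Z\setminus\mathcal C|\ge c_0$. It therefore suffices to find such an $x$ at bounded distance from $\Delta$.

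Let $\Delta(t)=\Delta+[-t,t]^d$. Given one colour, the other is Poisson on its allowed region. Hence, outside an event of probability $\varepsilon$, all cells of $\Delta$ are pure in each of two cases:

- $\Delta(3)$ has no red point;
- $\Delta(3)\subset\Lambda$ and it has no blue point.

In the remaining case, $\Delta(3)$ contains a red point and a point with $\rho\le1$. We must find a nearby point with $\rho\ge2$.

For integer $t$, let $W_t$ be the union of the cells of $\Delta(t)$ containing red points. Let $W'_t$ consist of $W_{t-2}$ and the cells adjacent to it. The set $W'_t$ is covered by the balls centred in $\Delta(t)$, and meets no other ball. Comparing with the empty configuration in $\Delta(t)$, we see that each value of $W_t$ has conditional probability at most $\exp(z|W_t|-z|W'_t|)$. So, for fixed $t_0$, with probability $1-\varepsilon$ we have $|W_t|\ge|W'_t|$ for all $9\le t\le t_0$.

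If $\rho<2$ throughout $\Delta(t_0)$, every cell of $W_{t-6}$ is within distance $3$ of a cell of $W'_t\setminus W_{t-2}$. Hence $|W_t|\ge(1+c)|W_{t-6}|$. As $W_3\ne\emptyset$, this exponential growth is impossible for a large $t_0=t_0(d)$. This proves the bound for irregular cells.

The mean of the integral equals the mean volume of $\{x\in\Delta\cap\Lambda:x\notin U(\eta),\ v>0\}$. If $B(x,\delta)\subset\Lambda\setminus U(\eta)$, then, given $\eta$, with probability tending to $1$ every ball of radius $\delta/2$ in $B(x,\delta)$ contains a red point. In that case $v(x,\omega)=0$. The other relevant $x$ are within $\delta$ of $\partial\Lambda$, or have distance in $[1,1+\delta]$ from $\eta$. They have volume at most $C\delta$, since Voronoi regions are star-shaped. Let $z\to\infty$ and then $\delta\to0$. ∎

### Good and bad points

Fix an integer $r_0\ge100(R+d)$, and put $r_j=100^jr_0$, $r_{-1}=0$. Let $J$ be the first index with $r_J\ge\log L$, and write
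$$r=r_J,\qquad M=C_z\,r^CP(Cr).$$
The constants in $M$ may change from line to line, but $M$ is always linear in $P$.

The *points of level $j$* form the grid $(r_j/10d)\mathbb Z^d$. Choose a smooth partition of unity $(\varphi_y)$ indexed by these points, with $\varphi_y\not\equiv0$ supported in $B(y,r_j)$ and $|\nabla\varphi_y|\le C$.

A point $y$ of level $j$ is *bad* if a contour of diameter $\ge r_j$ meets the shell $\{19r_j\le|x-y|\le23r_j\}$. Otherwise it is *good*. At level $J$, points farther than $L$ from $\Lambda$ are declared good. It is essential that the status of $y$ depends only on $\sigma$ in $\{17r_j<|x-y|<25r_j\}$, and not on $\sigma$ near $y$.

Let $N$ be the number of bad points of level $J$. It measures the amount of phase boundary. A point of a contour of diameter $\ge r$ that lies within $L/2$ of $\Lambda$ has a bad point of level $J$ within distance $22r$.

**Lemma 6.** *Let $y$ have level $j$, and let the bounded function $w\ge0$ depend only on $\sigma$ outside $B(y,25r_j)$. Let $h$ be one of the following:*

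*(i) $h=1_{\{y\text{ good}\}}T^\circ(A)$, where $A$ is supported in $B(y,r_j)$, depends only on $\sigma$ outside $B(y,25r_j)$, and satisfies $Cr_j^d\Vert A\Vert_\infty\le w$;*

*(ii) $h=w\,1_{\{y\text{ good}\}}1_{\{\text{a contour of diameter}\ \ge r_{j-1}\text{ meets }B(y,2r_j)\}}$.*

*Then, for $0<t\le1$,*
$$\mathbb Eg^2h\le(t+e^{-czr_j})\,\mathbb Eg^2w+\frac Mt\,\mathbb E\big[w\,\gamma(B(y,24r_j))\big].$$

*Proof.* For any $\mathcal F$ and $\hat g=\mathbb E[g|\mathcal F]$ we have $|g^2-\hat g^2|\le tg^2+(2/t)(g-\hat g)^2$. Therefore, for any bounded $h$,
$$\mathbb Eg^2h\le\mathbb E\big[g^2\,\mathbb E[h|\mathcal F]_+\big]+t\,\mathbb Eg^2|h|+\frac2t\,\mathbb E\big[|h|(g-\hat g)^2\big].\tag{3.5}$$

Let $\mathcal F^{\rm vap}$ be generated by the red clusters not contained in $B(y,20r_j)$ and the blue points outside $B(y,21r_j)$. Let $G^{\rm vap}$ be the event that these clusters avoid $B(y,18.5r_j)$. On this event, the conditional law of the remaining red points is $q_V$, where $V\subset B(y,20r_j)$ agrees with $\Lambda$ in $B(y,18r_j)$.

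Define $\mathcal F^{\rm liq}$ and $G^{\rm liq}$ by exchanging the colours, and require in $G^{\rm liq}$ also that $B(y,21r_j)\subset\Lambda$. Both events are determined outside $B(y,17r_j)$. If $y$ is good, one of them occurs, by Lemma 1 applied to the shell. (If the sea is red, the whole shell is within $r_j+1$ of $\Lambda$, which gives the required inclusion.)

Split $h$ into its parts on $G^{\rm vap}$ and on $G^{\rm liq}\setminus G^{\rm vap}$, and apply (3.5) to each with its own $\sigma$-algebra. The conditional mean is at most $we^{-czr_j}$. In case (ii) this is Lemma 2(a). In case (i) it follows from Lemma 2(b) with $V'=\Lambda$, together with Lemma 4 for the liquid part.

It remains to show, for both $\sigma$-algebras, that
$$\mathbb E\big[w1_G(g-\hat g)^2\big]\le M\,\mathbb E\big[w\gamma(B(y,24r_j))\big].\tag{3.6}$$
For the vapour this is the Poincaré inequality for $q_V$.

For the liquid, work conditionally on $\mathcal F^{\rm liq}$ and split the variance by conditioning on $\eta$. Given $\eta$, the red points are Poisson, so the inner variance is bounded by the sum of the means of the $\gamma_k$. To $\bar g=\mathbb E[g|\eta]$ apply the Poincaré inequality for the blue measure $q_V$. Let $g_k=\mathbb E_q[g|\omega\setminus\Delta_k^+]$. Its mean given $\eta$ does not depend on $\eta\cap\Delta_k$. By Jensen's inequality, the $k$-th term in the Dirichlet form of $\bar g$ is thus at most the mean of $(g-g_k)^2$. Finally, drop $1_G$ and apply (3.1) in $\Delta_k^+$. This is allowed because $\mathbb E[w|\omega]$ does not depend on $\omega\cap\Delta_k^+$. ∎

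Let $\theta_j=\sum\varphi_y$, summed over the bad points of level $j$, and let $\theta=\theta_J$. We first show that phase boundaries carry positive stress.

**Proposition 1.** $\;N\preceq C\,T^\circ(\theta\,\mathrm{Id})+L^{-2}+M\mathcal E.$

*Proof.* Put $\vartheta_j=\theta_j\theta_{j+1}\cdots\theta_J$. A point $y$ of level $j<J$ is *live* if $\vartheta_{j+1}$ does not vanish identically on $B(y,30r_j)$. The restriction of $\vartheta_{j+1}$ to this ball depends only on $\sigma$ outside $B(y,25r_j)$. At level $J$, the live points are those within $2L$ of $\Lambda$.

A live point of level $j$ is *exceptional* if it is good and a contour of diameter $\ge r_{j-1}$ meets $B(y,2r_j)$. Let $N_j$ and $X_j$ count the live and the exceptional points of level $j$, and put $X=\sum_jr_j^dX_j$. Let $m$ count the impure cells in which $\vartheta_0$ takes the value $1$.

We start with a deterministic observation.

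$(*)$ *Suppose that $\vartheta_j(x)>0$, $\vartheta_j(x')<1$ and $|x-x'|\le24r_j$, and that a contour of diameter $\ge r_{j-1}$ passes within $r_j$ of $x'$. Then for some $l\ge j$ there is an exceptional point of level $l$ within $r_l$ of $x'$.*

Indeed, $\theta_l(x')<1$ for some $l\ge j$, so there is a good $y$ of level $l$ within $r_l$ of $x'$. It is live because of $x$. If $l=j$, it is exceptional by assumption. If $l>j$, then $\theta_{l-1}(x)>0$ provides the required contour within $24r_{l-1}$ of $x$.

Now let $\vartheta_j(x)>0$ with $j\ge1$. Some point $x'$ within $24r_j$ of $x$ lies on a contour of diameter $\ge r_j$. This contour crosses all the smaller shells around $x'$, so $\theta_l(x')=1$ for $l<j$. Either $\vartheta_0(x')=1$, or $(*)$ applies. Counting points, we get
$$N,\ N_0,\dots,N_{J-1}\le C(m+X).\tag{3.7}$$
By $(*)$ with $j=0$, for all but $CX$ impure cells the function $\vartheta_0$ is identically $0$ or identically $1$ on the $r_0/2$-neighbourhood of the cell.

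Every point of $\partial U$ lies in an impure cell. So, up to an error $CX$, the surface term of $T(\vartheta_0\mathrm{Id})$ is $d\int_{\mathcal C}\vartheta_0$. Also
$$1_U-1_\Lambda e^{-zv}\ge1_Z-1_\Lambda e^{-zv}1_{\{v>0\}}\quad\text{a.e.}$$
By the definition of irregular cells, it follows that
$$T(\vartheta_0\mathrm{Id})\ge cm-CX-C\sum_{y\text{ live of level }0}\ \sum_{\Delta\subset B(y,2r_0)}H(\Delta).$$
Apply (3.5) with $t=1/2$ to each inner sum, conditioning on $\sigma$ outside $B(y,5r_0)$, and use Lemma 5 and (3.1). The double sum is then $\preceq\varepsilon N_0+C_z\mathcal E$. By Lemma 2(a), the centring term in $T^\circ(\vartheta_0\mathrm{Id})$ is at most $\varepsilon N_0$ in absolute value. Thus
$$cm\preceq T^\circ(\vartheta_0\mathrm{Id})+CX+\varepsilon N_0+C_z\mathcal E.\tag{3.8}$$

Next,
$$\theta-\vartheta_0=\sum_{j<J}\ \sum_{y\text{ good of level }j}\vartheta_{j+1}\varphi_y.$$
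Apply Lemma 6(i) to each term, with $w=Cr_j^d1_{\{y\text{ live}\}}$ and $t=z^{-1}r_j^{-d-1}$. By (3.7),
$$T^\circ(\vartheta_0\mathrm{Id})\preceq T^\circ(\theta\,\mathrm{Id})+\varepsilon(m+X)+M\mathcal E.\tag{3.9}$$

In case (ii) of Lemma 6 we have $h\ge0$. So we may take $t=1/2$ in (3.5) and absorb the middle term. This gives $X_j\preceq2e^{-czr_j}N_j+M\mathcal E$. Hence, for large $z$,
$$X_J\preceq L^{-4}+M\mathcal E,\qquad X\preceq\varepsilon(m+X)+L^{-3}+M\mathcal E.\tag{3.10}$$
For large $z$, (3.7)–(3.10) yield $m+X\preceq CT^\circ(\theta\,\mathrm{Id})+CL^{-3}+M\mathcal E$. Now use (3.7) once more. ∎

We shall apply the virial identity to a dilation with a cutoff. Theorems 1 and 3 need different cutoffs, so we allow a general one. From now on, $y$ runs over the points of level $J$ within $5r$ of $\Lambda$.

Call $(\kappa_y)$ *admissible* if $0\le\kappa_y\le1$, $\kappa_y=1$ for bad $y$, and $\kappa_y$ depends only on $\sigma$ outside $B(y,17r)$. Put
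$$\Theta=\sum_y\kappa_y\varphi_y,\qquad\Psi(x)=\Theta(x)\,x,$$
$$\beta_y=\frac{\kappa_y}L+\max_{|y'-y|\le2r}|\kappa_y-\kappa_{y'}|+\kappa_y1_{\{\operatorname{dist}(y,\partial\Lambda)\le2r\}}.$$

**Proposition 2.** *For admissible $(\kappa_y)$ and $0<\delta<1$,*
$$\mathbb Eg^2N\le\mathbb Eg^2\Big[C\operatorname{Vir}(\Psi)+\delta\sum_y\beta_y+\frac1L\Big]+ML\,\mathcal E(g)+\frac{ML^2}\delta\sum_y\mathbb E\big[\beta_y\gamma(B(y,6r))\big].$$

*Proof.* On $\partial\Lambda$ we have $x\cdot n=L$. So (3.4) gives
$$T^\circ(\theta\,\mathrm{Id})=\operatorname{Vir}(\Psi)-T^\circ(A)+\sum_y\kappa_yh_y,$$
where
$$A=(\Theta-\theta)\mathrm{Id}+x\otimes\nabla\Theta,\qquad h_y=L\int_{\partial\Lambda}\varphi_y\big(\mathbb Ee^{-zv}-e^{-zv}\big).$$
Only the values of $A$ within distance $1$ of $\Lambda$ matter. There $A$ vanishes outside the balls $B(y,r)$ with $y$ good, and $|A|\le CL\beta_y$ on $B(y,r/2)$.

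Split $A$ by the partition of unity of level $J-1$. A nonzero piece with a bad centre forces an exceptional point of level $J$ nearby. These pieces contribute at most $CLr^dX_J$, which is controlled by (3.10).

To a piece with a good centre apply Lemma 6(i), with $w=CLr^d\beta_y$ and $t=\delta/(CLr^d)$, where $y$ is the nearest point of level $J$. This is allowed, because $\beta_y$ and the piece are determined outside $B(y,15r)$. The exponential errors sum to at most $L^{-2}$.

Finally, $h_y$ is decreasing in $\omega$, and $|h_y|\le CLr^d$. Let $V$ be the union of the unit cubes of $\Lambda$ inside $B(y,6r)$. By Lemma 2(b), the mean of $h_y$ under $q_V$ is at most $L^{-d-2}$. By (3.5) with trivial $\mathcal F$,
$$h_y\preceq\delta+L^{-d-2}+\delta^{-1}ML^2\mathcal E\qquad\text{under }q_V.$$
By Lemma 3 this holds in $V$ with every boundary condition. Conditioning on the data that determine $\kappa_y$, we may therefore multiply it by $\kappa_y$. Summing over $y$ and using Proposition 1 completes the proof. ∎

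**Proposition 3.** $\;N\preceq C/L+ML^2\mathcal E.$

*Proof.* Take $\kappa_y=1_{\{y\text{ bad}\}}$. Then $\beta_y\le3$ and $\sum\beta_y\le CN$.

Write $\operatorname{Vir}(\Psi)=\sum_k\operatorname{Vir}(\Psi1_{\Delta_k})$. Each term is bounded by $C_zL$, and at most $Cr^dN$ terms are nonzero. The $k$-th term has mean zero given $\omega\setminus\Delta_k$ and $\eta\setminus\Delta_k^+$, since these determine $\Psi$ on $\Delta_k$. The corresponding conditional mean of $g$ is $E_kg$. Hence (3.5), with $t=\delta/(C_zLr^d)$, gives
$$\operatorname{Vir}(\Psi)\preceq\delta N+\delta^{-1}ML^2\mathcal E.$$
Insert this into Proposition 2 and take $\delta$ a small constant. ∎

**Proposition 4.** *Let $p=fq$, and add blue points to $p$ in the same way as to $q$. Then*
$$D(p\Vert q)\le M\big(\Phi(p)+\mathbb E_pN\big)+1/L.$$

*Proof.* Put $s=3r$.

*Step 1: measures with small clusters.* Suppose first that $p$-almost surely all red clusters have diameter $<s$. We claim that
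$$D(p\Vert q)\le M\Phi(p)+1/L.\tag{3.11}$$

Order the unit cubes of $\Lambda$. Let $Y_i$ consist of the clusters that meet $\Delta_i$ and no earlier cube. Let $Y'_i$ consist of the clusters not contained in the ball of radius $4s$ concentric with $\Delta_i$. Under $q$, given $Y_{<i}$, the remaining points have a law $q_V$. Given also $Y'_i$, they have a law $q_{V\setminus V_2}$. Given $Y_{\le i}$, they have a law $q_{V\setminus V_1}$.

For $p$-almost all values, $V_1$ and $V_2$ satisfy the hypothesis of Lemma 2(c). By Bayes' formula, the density of $q(Y_i\in\cdot\,|Y_{<i},Y'_i)$ with respect to $q(Y_i\in\cdot\,|Y_{<i})$ is then
$$\frac{q_V(O_1\cap O_2)}{q_V(O_1)q_V(O_2)}\le1+e^{-czr}.$$
The chain rule and convexity of relative entropy give
$$D(p\Vert q)\le\sum_i\big[\operatorname{Ent}(f|Y_{<i},Y'_i)+e^{-czr}\big].$$
By (3.1) and the Tightening Lemma, $q_{V\setminus V_2}$ satisfies (1.1) with constant $M$. Additional conditioning does not increase $\operatorname{Ent}(f|\cdot)$. So the $i$-th entropy is at most $M\sum D_k(p)$, summed over the cubes within $4s$ of $\Delta_i$. This proves (3.11).

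*Step 2: two colours.* Restrict all configurations to $[-3L,3L]^d$, and write $\nu=\nu_\Lambda$. For any law $\mu=F\nu$ put
$$\hat\Phi(\mu)=\sum_k\operatorname{Ent}(F\,|\,\sigma\text{ outside }\Delta_k^+).$$
If $F$ depends only on $\omega$, then $\hat\Phi(\mu)\le C_z\Phi(F)$ by (3.1).

Conversely, let $\bar\mu$ be the red marginal of a general $\mu$. Since $\eta$ is Poisson given $\omega$, we have $D(\mu\Vert\nu)\le D(\bar\mu\Vert q)+\hat\Phi(\mu)$. If $F'$ depends only on $\sigma$ outside $\Delta_k^+$, then $\mathbb E[F'|\omega]$ does not depend on $\omega\cap\Delta_k$. Convexity of $\psi$ therefore gives $\Phi(\bar\mu)\le\hat\Phi(\mu)$. So, if all red clusters have diameter $<s$ under $\mu$,
$$D(\mu\Vert\nu)\le M\hat\Phi(\mu)+1/L.\tag{3.12}$$

*Step 3: removing the droplets.* Let $S$ be the set of unit cubes of $\Lambda$ within distance $12s$ of a contour of diameter $\ge s$. Then $|S|\le Cr^dN$. Divide the other cubes of $\Lambda$ into classes by joining cubes at distance at most $2$.

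By Lemma 1, the $10s$-neighbourhood of each class has a sea colour. If it is red, the class is at distance at least $8s$ from $\partial\Lambda$. Let the label $\ell$ consist of $S$ and these colours.

Delete all points in $S$, and exchange the two colours in every class with a red sea. The result is an allowed configuration whose red clusters have diameter $<s$. Let $\mu=f\nu$, let $\mu_\ell$ be $\mu$ conditioned on the label, and let $\mu'_\ell$ be its image under this operation. We claim that
$$D(\mu_\ell\Vert\nu)\le D(\mu'_\ell\Vert\nu)+\hat\Phi(\mu_\ell)+C_z|S|,\qquad\hat\Phi(\mu'_\ell)\le\hat\Phi(\mu_\ell)+C_z|S|.\tag{3.13}$$

Let $\pi$ be the law of the two independent Poisson processes. On laws of allowed configurations, $D(\cdot\Vert\nu)$ and $D(\cdot\Vert\pi)$ differ by a constant. Each term of $\hat\Phi$ differs by at most $C_z$ from its analogue relative to $\pi$. The marginals of $\mu_\ell$ and $\mu'_\ell$ outside $S$ have the same entropy relative to $\pi$. The chain rule and (1.1) for $\pi$ in $S$ now give the first inequality.

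For the second, consider a block $\Delta_k^+$ that does not touch $S$. Its specification is at most changed by the exchange of colours, and forgetting $S$ decreases its term by convexity. Each of the at most $C|S|$ other terms increases by at most $C_z$, again by comparison with $\pi$.

*Step 4: the cost of the label.* By convexity and the chain rule,
$$D(\mu\Vert\nu)\le\mathbb E_\ell D(\mu_\ell\Vert\nu),\qquad\mathbb E_\ell\hat\Phi(\mu_\ell)=\hat\Phi(\mu)+\sum_k\mathsf H(\ell\,|\,\sigma\text{ outside }\Delta_k^+),$$
where $\mathsf H$ is conditional Shannon entropy under $\mu$.

Given $S$, the sea colours can be read outside $\Delta_k^+$: each sea contains a linked set of diameter $\ge s$ that avoids this block and meets the neighbourhood of its class. A change in $\Delta_k^+$ affects $S$ only within distance $Cr$. It can affect $S$ at all only if the outside configuration already forces a contour of diameter $\ge r$ within distance $2r$ of the block. Hence the last sum is at most $Cr^{2d}\mathbb E_pN$. Together with (3.12) and (3.13), this proves the proposition. ∎

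By the Auxiliary Theorem, $M\le C_z(\log L)^C$. Proposition 4, and Proposition 3 with $g=\sqrt f$, give
$$\operatorname{Ent}f\le C_zL^2(\log L)^C\Phi(f)+C_z\mathbb Ef.$$
(Proposition 3 extends to square integrable $g$ by truncation.) The Auxiliary Theorem also gives $\operatorname{Var}\sqrt f\le C_zL^2(\log L)^C\Phi(f)$. Now the Tightening Lemma yields Theorem 1. ∎

## 4. Proof of the Auxiliary Theorem and the Tightening Lemma

*Proof of the Auxiliary Theorem.* Let $V\subset\Lambda$, and let $\omega,\omega'$ be independent with law $q_V$. Condition on $\omega\cup\omega'$ and on the unordered division of each of its clusters into two parts. The choices of which part belongs to $\omega$ are then independent fair coins. (Exchanges between two copies are used for weak Poincaré inequalities in [24].)

Let $\omega^\xi$ result from $\omega$ by reversing the coin of the cluster $\xi$. Let $\mathcal A$ be the event that some cluster of $\omega\cup\omega'$ has diameter $\ge r$. We have $2\operatorname{Var}g=\mathbb E(g(\omega)-g(\omega'))^2$. Applying the Efron–Stein inequality to the coins outside $\mathcal A$, we get, for $\mathbb Eg=0$,
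$$\operatorname{Var}g\le\frac12\,\mathbb E\sum_{\operatorname{diam}\xi<r}\big(g(\omega)-g(\omega^\xi)\big)^2+2\,\mathbb E\big[g(\omega)^21_{\mathcal A}\big].\tag{4.1}$$

At most $C$ clusters meet a given unit cube. Let $\hat g$ be the conditional mean of $g$ given the clusters of $\omega$ that leave the $3r$-neighbourhood of this cube. Reversing a cluster of diameter $<r$ that meets the cube preserves the measure and does not change $\hat g$. These clusters therefore contribute at most $C\mathbb E(g-\hat g)^2$. By the definition of $P(Cr)$, the first term of (4.1) is at most $M\mathcal E(g)$.

Let $u(\omega)$ be the probability of $\mathcal A$ when $\omega$ is fixed and $\omega'\sim q_\Lambda$. It is increasing in $\omega$. It dominates the corresponding probability for $\omega'\sim q_V$. Let $u_y(\omega)$ be the same probability with $\omega\cup\omega'$ restricted to $B(y,2r)$.

Now work under $\nu_\Lambda$. If $N=0$, Lemma 1 shows that all red clusters have diameter $<r$, so $G^{\rm vap}$ occurs at every $y$. Hence
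$$u\le N+\sum_y1_{G_y^{\rm vap}}u_y.$$
By Lemma 2(a), the conditional mean of the $y$-th term given $\mathcal F_y^{\rm vap}$ is at most $e^{-czr}$. From (3.5) with $t=1/2$, (3.6) and Proposition 3 we obtain $u\preceq1/4+ML^2\mathcal E$. By Lemma 3 this also holds under $q_V$. Substituting into (4.1), we find for large $L$
$$P(L)\le C_zL^2(\log L)^CP(C\log L).\tag{4.2}$$

By (3.1), $P$ is finite. Since (4.2) is linear in $P$, induction gives $P(L)\le C_zL^3$. Inserting this into the right side of (4.2) completes the proof. ∎

The Tightening Lemma plays the role of Rothaus' lemma [25]. Conditional entropy is not invariant under subtracting a constant from $\sqrt f$, so we argue by truncation.

*Proof of the Tightening Lemma.* Let $\mathbb Ef=1$. We use that $\psi(s,t)$ is comparable to $(\sqrt s-\sqrt t)^2\log(e+s/t)$. For $j=1,2,4,8,\dots$ put
$$w_j(s)=\min\{se^{-j},\,1,\,e^js^{-1/2}\},\qquad\phi(s)=s\,w_j(s)\min\{1,(\sqrt s-2)_+^2\}.$$
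Then $w_j=1$ on $[e^j,e^{2j}]$ and $\sum_j\sqrt{w_j}\le C$. The function $\phi$ is increasing.

Let $m=\mathbb E\phi(f)\le1$, and $\lambda=\log(1/m)$. Indices with $m=0$ can be ignored. We claim that
$$\psi\big(\phi(s)+m,\phi(t)+m\big)\le C\Big(1+\frac\lambda j\Big)\Big(\sqrt{w_j(s)}+\sqrt{w_j(t)}\Big)\psi(s,t).\tag{4.3}$$
First,
$$\big(\sqrt{\phi(s)}-\sqrt{\phi(t)}\big)^2\le C\big(w_j(s)+w_j(t)\big)(\sqrt s-\sqrt t)^2.$$
This follows by differentiation if $1/4\le s/t\le4$, and from $\phi(s)\le sw_j(s)$ otherwise. Next, if $s\le t$ or $t\ge9$, the logarithmic factor on the left of (4.3) is at most $C\log(e+s/t)$. If $s>t$ and $t<9$, it is at most $C\log(e+s/t)+\lambda$. In this last case both $\sqrt{w_j(s)}$ and $\sqrt{w_j(t)}$ are at most $Cj^{-1}\log(e+s/t)$. This proves (4.3).

Apply (4.3) with $s=f$ and $t=E_kf$. We get $\Phi(\phi(f)+m)\le(1+\lambda/j)\Phi_j$, with numbers $\Phi_j$ satisfying $\sum_j\Phi_j\le C\Phi(f)$. Put
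$$m_j=\mathbb E[f;\ f\ge9,\ e^j\le f\le e^{2j}],\qquad R_j=\mathbb E\big[f\sqrt{w_j(f)};\ f>4\big].$$
Then $m_j\le m\le R_j$. Since $x\log x\ge-\sqrt x$,
$$\operatorname{Ent}(\phi(f)+m)\ge\mathbb E\big[\phi(f)\log(\phi(f)/m)\big]-2m\ge jm_j+m\lambda-CR_j.$$
The first hypothesis therefore gives
$$jm_j+m\lambda\le K_1(1+\lambda/j)\Phi_j+CK_2R_j.$$
If $m\ge K_1\Phi_j/j$, the terms with $\lambda$ can be dropped. Otherwise $jm_j\le jm\le K_1\Phi_j$. In both cases $jm_j\le K_1\Phi_j+CK_2R_j$. Summing over $j$,
$$\mathbb E[f\log f;\ f\ge9]\le CK_1\Phi(f)+CK_2\mathbb E[f;\ f>4].$$
Both $\mathbb E[f;f>4]$ and $\mathbb E[\psi(f,1);f<9]$ are at most $C\mathbb E(\sqrt f-1)^2\le C\operatorname{Var}\sqrt f$. The second hypothesis finishes the proof. ∎

## 5. Proof of Theorems 2 and 3

From now on $M$ denotes any quantity of the form $C_z(\log L)^C$.

Both lower bounds use a cube filled with liquid. Condition $\nu_\Lambda$ on having no blue points in $[-L-1,L+1]^d\setminus[-L+1,L-1]^d$. Inside $\Lambda$ the result is $\nu_{[-L+1,L-1]^d}$ with the colours exchanged. Its red marginal $p_0$ satisfies
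$$dp_0/dq\le\exp(C_zL^{d-1}).\tag{5.1}$$

*Proof of Theorem 2.* We may take $L$ large. Let $F(\omega)$ count the unit cubes of $\Lambda$ for which $\omega$, restricted to the concentric ball of radius $10r$, has a cluster of diameter $\ge3r$. By Lemmas 1 and 2(a),
$$q(F=0)\ge1-1/L,\qquad p_0(F\ge L^d)\ge1/2.$$
By (5.1), we can choose $\lambda=C_z/L$ so that $\mathbb E_qe^{\lambda F}\ge L$. Let $p$ have density proportional to $e^{\lambda F}$. Then $p(F=0)\le1/L$, so $D(p\Vert q)\ge1$.

Changing $\omega$ in $\Delta_k$ changes $F$ by at most $Cr^d$. If no contour of diameter $\ge r$ comes within $30r$ of $\Delta_k$, it does not change $F$ at all. Indeed, by Lemma 1, in a blue sea all red clusters remain smaller than $3r$. In a red sea each affected ball contains a linked set of diameter $\ge3r$ that avoids $\Delta_k$. Therefore
$$\sum_kD_k(p)\le M\lambda^2\,\mathbb E_pN.$$

If $N\ge Cj$, there are $j$ well separated contours of diameter $\ge r$ near $\Lambda$. By (3.3) this has probability at most $(CL^de^{-czr})^j\le10^{-j}$. Thus $\mathbb Ee^{cN}\le C$, and the entropy inequality gives $\mathbb E_pN\le C(D(p\Vert q)+1)$. Hence $\sum_kD_k(p)\le ML^{-2}D(p\Vert q)$. ∎

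*Proof of Theorem 3.* Let $\mathcal K$ be the Dirichlet form of the conservative dynamics. For a function $F$ on $\Lambda$ put
$$\mathcal Q(F)=\iint_{|x-x'|_\infty\le2}\big(F(x)-F(x')\big)^2dx\,dx'+\int_{\text{boundary layer}}F^2dx.$$
Since $b$ is bounded above and below, (3.2) shows that $\mathcal K(g,g)$ is within a factor $C_z$ of $\mathbb E\mathcal Q(F)$, where
$$F(x)=g(\omega\cup x)-g(\omega).$$
Relative entropy is dissipated at the rate $I(f)=\mathcal K(f,\log f)\ge4\mathcal K(\sqrt f,\sqrt f)$.

A direct comparison of $\mathcal E$ with $\mathcal K$ costs a factor $L^2$, and would lead to $L^4$. We gain a factor $L$ by a better choice of the cutoff.

*Step 1: a weighted inequality.* Write $\langle x\rangle=1+|x|$. For $w\ge0$ with value $w_k$ on $\Delta_k\subset\Lambda$, put $\Vert w\Vert_*=\sup_l\sum_kw_k\langle k-l\rangle^{1-d}$. Then
$$\int_\Lambda wF^2\le CL\,\Vert w\Vert_*\,\mathcal Q(F).\tag{5.2}$$
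To see this, let $F_k$ be the mean of $F$ on $\Delta_k$, extended by $0$ outside $\Lambda$. Let $a_l^2$ be the part of $\mathcal Q(F)$ with $x\in\Delta_l$. Averaging over rays from $k$ gives the usual potential estimate $|F_k|\le C\sum_l\langle k-l\rangle^{1-d}a_l$. By the Cauchy–Schwarz inequality,
$$\int_{\Delta_k}F^2\le F_k^2+a_k^2\le CL\sum_l\langle k-l\rangle^{1-d}a_l^2,$$
and (5.2) follows.

The Poisson process in $\Delta_k$ satisfies the Poincaré inequality $\operatorname{Var}g\le z\,\mathbb E\int_{\Delta_k}F^2$ [26]. By bounded perturbation, $E_k\gamma_k\le C_zE_k\int_{\Delta_k}F^2$. With $w=1$ in (5.2), we get
$$\mathcal E(g)\le C_z\,\mathbb E\int_\Lambda F^2\le C_zL^2\mathcal K(g,g).\tag{5.3}$$

*Step 2: the cutoff.* In the following sums $y'$ runs over all bad points of level $J$. Put $\kappa_y=1$ for bad $y$, and otherwise
$$\kappa_y=\min\Big\{1,\sum_{|y'-y|\ge50r}\big(r/|y-y'|\big)^{d-1}\Big\}.$$
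This family is admissible. Define
$$u_1(y)=\sum_{y'}\Big\langle\frac{y-y'}r\Big\rangle^{1-d},\qquad u_0(y)=\sum_{y'}\Big\langle\frac{y-y'}r\Big\rangle^{-d}.$$
Then $\kappa_y\le Cu_1(y)$. The differences in $\beta_y$ are at most $Cu_0(y)$. They vanish if $u_1(y)$ exceeds a constant $C_1$, because then $\kappa=1$ at $y$ and its neighbours. Summing over $y$, and over the points near $\partial\Lambda$ for the last term of $\beta_y$, we get
$$\sum_y\beta_y\le CN\log L.\tag{5.4}$$

Let $w_k$ be the sum of $\beta_y$ over the $y$ within $7r$ of $\Delta_k$. We claim that, for every configuration,
$$\Vert w\Vert_*\le M.\tag{5.5}$$
For the first and last terms of $\beta_y$ this follows from $\kappa_y\le1$. For the middle term, fix $x$, and let $y_0$ be a point of $\{u_1\le C_1\}$ nearest to $x$. All $y$ in this set satisfy $|y-y_0|\le2|y-x|$. Hence
$$\sum_{u_1(y)\le C_1}u_0(y)\Big\langle\frac{y-x}r\Big\rangle^{1-d}\le C\sum_yu_0(y)\Big\langle\frac{y-y_0}r\Big\rangle^{1-d}\le Cu_1(y_0)\log L\le C\log L.$$
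Here we used that the convolution of $\langle\cdot\rangle^{-d}$ and $\langle\cdot\rangle^{1-d}$ is at most $C\langle\cdot\rangle^{1-d}\log L$ at distances up to $CL$. This proves (5.5).

By Step 1, and since $\beta_y$ is determined outside $B(y,15r)$, the last two terms of Proposition 2 are at most $\delta^{-1}ML^3\mathcal K(g,g)$.

*Step 3: the virial term.* The value $\Psi(x)$ does not depend on $\sigma$ near $x$. So (3.2) gives
$$\mathbb Eg^2\operatorname{Vir}(\Psi)=-\frac1z\,\mathbb E\int_\Lambda G\;\Psi\cdot\nabla b\,dx,\qquad G(x)=g(\omega\cup x)^2-g(\omega)^2.$$
Let $G_k$ be the mean of $G$ on $\Delta_k$. Put $\tilde G=\sum_kG_k\chi_k$, where $(\chi_k)$ is a smooth partition of unity on $\Lambda$ with bounded gradients, and $\chi_k$ is supported in $\Delta_k^+$. Estimate the integral of $(G-\tilde G)\Psi\cdot\nabla b$ directly, and integrate $\tilde G\,\Psi\cdot\nabla b$ by parts.

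We have $b,|\nabla b|\le C_z$. On $\Delta_k^+$ we have $|\Psi|\le CL\min(1,Lw_k)$ and $|\operatorname{div}\Psi|\le CLw_k$. On $\Delta_k^+\cap\partial\Lambda$ we have $|\Psi|\le CLw_k$. Thus
$$\Big|\int_\Lambda G\,\Psi\cdot\nabla b\Big|\le C_z\sum_k\Big[L^{3/2}\sqrt{w_k}\iint_{\Delta_k\times(\Delta_k^+\cap\Lambda)}|G(x)-G(x')|+Lw_k\int_{\Delta_k}|G|\Big].$$
Now $G=F(2g+F)$, and
$$|G(x)-G(x')|\le|F(x)-F(x')|\,\big(2|g|+|F(x)|+|F(x')|\big).$$
By Young's inequality, (5.2) and (5.5), the last sum is at most
$$\delta g^2\sum_kw_k+\delta^{-1}ML^3\mathcal Q(F).$$
By (5.4), $\sum_kw_k\le MN$. Choosing $\delta$ of order $1/M$ in Proposition 2, we conclude that
$$\mathbb Eg^2N\le\frac CL\,\mathbb Eg^2+ML^3\mathcal K(g,g).\tag{5.6}$$

*Step 4: the local entropies.* Let $f=g^2$ be a density with $f\le\exp(L^{d+3})$. We claim that
$$\Phi(f)\le ML^2I(f)+1/L.\tag{5.7}$$
At the price of a factor $C_z$, replace $Q^{(k)}$ by the Poisson law in $\Delta_k$. Split the entropy by conditioning on the number $j$ of particles in $\Delta_k$.

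Given $j$, the positions are independent and uniform. Tensorization and the bound $\operatorname{Ent}f\le\operatorname{Cov}(f,\log f)$ show that their entropy is at most $C_z$ times the part of $I(f)$ due to jumps inside $\Delta_k$.

It remains to bound $\operatorname{Ent}h^2$, where $h(j)^2=\mathbb E[f|j]$. Rothaus' inequality [25] states that $\operatorname{Ent}h^2\le\operatorname{Ent}(h-\mathbb Eh)^2+2\operatorname{Var}h$. For the Poisson weights $\pi_j$ and any $H\ge0$ we have $\operatorname{Ent}H\le\mathbb E[H\log(1/\pi_j)]$. Thus
$$\operatorname{Ent}h^2\le C_z\,\mathbb E\big[(1+j)\log(2+j)\,(h-\mathbb Eh)^2\big].$$
The terms with $j>L^{d+4}$ contribute at most $e^{-L}$, by the bound on $f$. For the others use the identity $\mathbb E[jH(j)]=z\,\mathbb EH(j+1)$ and the Poincaré inequality for the Poisson distribution. They contribute at most
$$C_z\log L\;\mathbb E\big(h(j+1)-h(j)\big)^2\le C_z\log L\;\mathbb E\int_{\Delta_k}F^2,$$
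where the last step is Minkowski's inequality. Summing over $k$ and using (5.3), we get (5.7).

Proposition 4, (5.6) and (5.7) now give
$$D(fq\Vert q)\le ML^3I(f)+M/L\qquad\text{if }f\le\exp(L^{d+3}).\tag{5.8}$$

*Step 5: the upper bound.* Start from at most $L^{d+1}$ particles, and run the dynamics for time $C_z\log L$. Every particle moves at a rate between $1/C_z$ and $C_z$. So, with probability at least $1-1/L$, every initial particle has jumped or died, and there have been at most $L^{d+2}$ transitions.

On this event every position was drawn from a bounded density. Sum over the at most $(CL^{d+2})^{L^{d+2}}$ sequences of transitions, and integrate out the times and the abandoned positions. This shows that the law conditioned on the event has density at most $\exp(L^{d+3})$ with respect to $q$.

The dynamics preserves this bound. By (5.8), after a further time $t$ the relative entropy is at most
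$$L^{d+3}e^{-t/(ML^3)}+M/L.$$
Pinsker's inequality gives $t_{\rm mix}\le C_zL^3(\log L)^a$.

*Step 6: the lower bound.* Let $\varphi\ge0$ be smooth, supported in $[-1/2,1/2]^d$, with integral $1$. Put
$$\mathcal N(\omega)=\frac1{zL^d}\sum_{x\in\omega}\varphi(x/L).$$
By (3.2) and Lemma 2(a), $\mathbb E_q\mathcal N\le\varepsilon$. Under $p_0$, the red points form a Poisson process from which an expected fraction at most $\varepsilon$ has been removed. So $u=\min\{1,(3\mathcal N-1)_+\}$ satisfies $\mathbb E_{p_0}u-\mathbb E_qu\ge0.8$.

Let $p_t=f_tq$ be the law at time $t$ started from $p_0$. A jump changes $u$ by at most $CL^{-d-1}$, and births and deaths do not change it. The bound (5.1) persists in time, and $q$ is dominated by the Poisson process. Hence the mean number of particles under $p_t$ is at most $C_zL^d$. The Cauchy–Schwarz inequality gives
$$\Big|\frac d{dt}\mathbb E_{p_t}u\Big|=|\mathcal K(f_t,u)|\le C_z\sqrt{L^{-d-2}\,I(f_t)}.$$
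Also $\int_0^\infty I(f_t)\,dt\le D(p_0\Vert q)\le C_zL^{d-1}$. Therefore
$$|\mathbb E_{p_t}u-\mathbb E_{p_0}u|\le C_z\sqrt{t/L^3}.$$
Thus $p_t$ is at total variation distance at least $1/2$ from $q$ for $t\le L^3/C_z$. Under $p_0$, the probability of having more than $L^{d+1}$ particles tends to $0$. Hence $t_{\rm mix}\ge L^3/C_z$. ∎
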